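\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathsf{box}}
\newcommand{\Nb}{\mathsf{Neighbor}}

\title{A Simple Polylogarithmic Algorithm for Testing Pattern Freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A function $f:[n]\to\R$ is $\pi$-free, for a permutation $\pi$ of length $k$, if no $k$ of its values, read from left to right, are ordered as in $\pi$. Newman and Varma proved that, for constant $k$ and $\eps$, this property can be $\eps$-tested with one-sided error using $n^{o(1)}$ queries. We give a short proof of their theorem that also improves the bound to $O_k\big((\eps^{-1}\log n)^{O(k^2)}\big)$, confirming their conjecture that polylogarithmically many queries suffice. The tester is not recursive, and the only outside result in its analysis is the Marcus--Tardos theorem.
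\end{abstract}

\section{Introduction}

Let $\pi:[k]\to[k]$ be a permutation. A \emph{$\pi$-appearance} in a function $f:[n]\to\R$ is a tuple $T=(T_1,\dots,T_k)$ of indices $T_1<\dots<T_k$ such that $f(T_a)<f(T_b)$ exactly when $\pi(a)<\pi(b)$. A function without such a tuple is \emph{$\pi$-free}, and a function that disagrees with every $\pi$-free function on at least $\eps n$ indices is \emph{$\eps$-far} from $\pi$-free. A one-sided error \emph{$\eps$-tester} is a randomized algorithm that queries values of $f$, always accepts if $f$ is $\pi$-free, and rejects with probability at least $2/3$ if $f$ is $\eps$-far. The case $\pi=(2,1)$ is monotonicity testing, which takes $\Theta(\log n)$ queries for small constant $\eps$~\cite{EKKRV,Fischer}.

Newman, Rabinovich, Rajendraprasad and Sohler~\cite{NRRS} introduced the general problem. They gave testers with $(\eps^{-1}\log n)^{O(k^2)}$ queries for monotone $\pi$ and with $(\eps^{-1}\log n)^{O(1)}$ queries for $k=3$, and asked whether every pattern has a polylogarithmic tester. The monotone case was later brought down to $O_{k,\eps}(\log n)$ queries~\cite{BCLW,BLW}, and Zhang~\cite{Zhang} improved the case $k=3$. For general patterns adaptivity is essential: Ben-Eliezer and Canonne~\cite{BC} showed that, for $k\ge3$, the hardest patterns have nonadaptive one-sided complexity $\Theta_{k,\eps}(n^{1-1/(k-1)})$.

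Newman and Varma~\cite{NV} gave an adaptive one-sided error tester for every $\pi$ with query complexity
\begin{equation}\label{eq:NV}
\tilde O\Big((k/\eps)^{\Theta(\log\log n)}\,n^{k/\log\log\log n}\Big),
\end{equation}
and conjectured that the true complexity is polylogarithmic for constant $k$. We know of no other proof of an $n^{o(1)}$ bound. In particular, \eqref{eq:NV} is the bound used in the recent work of Chandramouleeswaran, Mishra and Varma~\cite{CMV} on arrays with few distinct values.

\subsection{Our results}

We give a short proof of a stronger form of the Newman--Varma theorem. Logarithms are to base two, and $\kappa=2k^4\binom{k^2}{k}$ throughout.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ and every permutation $\pi$ of length $k$, $\pi$-freeness of functions $f:[n]\to\R$ has a one-sided error $\eps$-tester that makes at most
\[
\left\lceil \frac{12k\kappa\log^2(4n)}{\eps}\right\rceil^{2(k+1)^2}
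\]
queries.
\end{theorem}

For constant $k$ and $\eps$, the regime of~\cite{NV}, this is polylogarithmic in $n$. It implies~\eqref{eq:NV} even when $k\ge2$ and $\eps$ vary with $n$. Indeed, if $k\ge\log\log\log n$, then \eqref{eq:NV} allows us to read the whole input. Otherwise our bound is $(k/\eps)^{O(k^3)}(\log n)^{O(k^2)}$, where $k^3=o(\log\log n)$ and the second factor is $O(n^{1/\log\log\log n})$.

\subsection{Discussion of our techniques}

The tester repeats the following trial. It picks a random index, and then $k-1$ times adds a random \emph{neighbor} of an index it already holds. A neighbor is an index that is close in position or in value, at a randomly chosen scale. The tester rejects if the $k$ indices form a $\pi$-appearance.

For the analysis, we cut the plot of $f$ into vertical stripes and horizontal layers at every dyadic scale. The proof has three steps.
\begin{enumerate}
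\item Collect disjoint appearances greedily, taking first those that are visible in the coarsest grids. By the Marcus--Tardos theorem, what remains after each scale occupies few boxes of that scale. This yields many disjoint appearances that lie in dense boxes at \emph{all} relevant scales at once.
\item If $y$ lies in dense boxes and its value is close to $f(x)$, then a binary search from $x$ that keeps a short list of candidates finds the stripe of $y$. So we can sample indices close in value almost as easily as indices close in position.
\item The trial need not complete any particular appearance. When the next missing index is at scale $w$ from the known ones, there are $w/\mathrm{polylog}\,n$ substitutes for it, and a random neighbor hits each with probability at least $1/(w\,\mathrm{polylog}\,n)$.
\end{enumerate}

\paragraph{Relation to earlier work:}
From Newman and Varma~\cite{NV} we take the grid of stripes, layers and dense boxes, the use of the Marcus--Tardos theorem to make it sparse, and the observation that the connected components of an appearance can be replaced independently (our Lemma~\ref{lem:exchange} is a version of it). We prove what we need of these from scratch. Guillemot and Marx~\cite{GM} had earlier combined the Marcus--Tardos theorem with connected subpatterns over a sequence of coarsenings, for exact pattern matching. Sampling at random dyadic scales, and using a binary search to find a nearby value, go back to the testers of~\cite{NRRS} for monotone patterns and for $(1,3,2)$, respectively.

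The simplification comes from the greedy choice in the first step, together with a search that needs no knowledge of the layers. The algorithm of~\cite{NV} learns a grid, sparsifies it and recurses into its components, and its distance parameter shrinks at every level. Here the layers occur only in the analysis, and we sparsify once. As a result we need no recursion, no procedure for estimating a grid, no generalized testing problem with prescribed boxes, and no erasure-resilient testers.

\subsection{Open directions}

We have not optimized the exponent in Theorem~\ref{thm:main}, and we do not know whether $O_{k,\eps}(\log n)$ queries suffice for every pattern. Our argument also leaves open the problem from~\cite{NV} of testing for appearances whose indices must lie in prescribed regions.

\paragraph{Organization:}
Section~\ref{sec:prelim} sets up the grids. Sections~\ref{sec:sparse}, \ref{sec:neighbor} and~\ref{sec:test} carry out the three steps above.

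\section{Preliminaries}\label{sec:prelim}

Fix $\pi$. If $k=1$, no function is $\pi$-free and the tester just rejects, so let $k\ge2$. We write \emph{appearance} for $\pi$-appearance and call $T_1,\dots,T_k$ the \emph{legs} of $T$. The legs of an appearance have distinct values. A \emph{matching} is a set of appearances no two of which have a common leg. We use one outside result.

\begin{lemma}[Marcus and Tardos~\cite{MT}]\label{lem:MT}
Every set of more than $\kappa m$ points of $[m]\times[m]$ contains points $(p_1,q_1),\dots,(p_k,q_k)$ such that $p_1<\dots<p_k$, and $q_a<q_b$ exactly when $\pi(a)<\pi(b)$.
\end{lemma}

\subsection{From Hamming distance to deletion distance}\label{sec:deletion}

If $g$ is a nondecreasing map on indices, then $g$ sends every appearance in $f\circ g$ to an appearance in $f$, because legs have distinct values. This has two standard consequences.

First, if $f$ is $\eps$-far from $\pi$-free, then
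\begin{equation}\label{eq:far}
\text{every set $P\subseteq[n]$ that contains no appearance omits at least $\eps n$ indices.}
\end{equation}
For nonempty $P$, let $g(x)$ be the largest element of $P$ that is at most $x$, or $\min P$ if there is none. Then $f\circ g$ is $\pi$-free and agrees with $f$ on $P$, which gives~\eqref{eq:far}.

Second, we may pad $f$ with copies of $f(n)$ until its length is a power of two. This preserves $\pi$-freeness, and it preserves~\eqref{eq:far} with $\eps/2$ in place of $\eps$.

From now on, $n$ is a power of two and the analysis assumes~\eqref{eq:far}. We account for the padding at the very end. A \emph{scale} is one of the numbers $1,2,4,\dots,n$, and $L=1+\log n$ is the number of scales. Our parameters are
\[
d=\lceil 6k\kappa L^2/\eps\rceil \qquad\text{and}\qquad \gamma=d^{-2k-1}.
\]
Note that $d\ge 6L$ and $d\ge 2k^2\ge 4k$.

\subsection{Grids at all scales}

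Define the \emph{height} of an index $x$ by
\[
h(x)=|\{z: f(z)<f(x)\}|+|\{z: f(z)\le f(x)\}|\in[2n].
\]
This is essentially twice the mid-rank of $f(x)$, and it lets us handle repeated values with no extra work. Equal values have equal heights, and if $f(x)<f(y)$, then
\begin{equation}\label{eq:height}
h(y)-h(x)\ \ge\ |\{z: f(x)\le f(z)\le f(y)\}|,
\end{equation}
since every $z$ counted on the right contributes more to $h(y)$ than to $h(x)$, and no $z$ contributes less.

For a scale $w$, partition $[n]$ into \emph{$w$-stripes} according to $\lceil x/w\rceil$, and into \emph{$w$-layers} according to $\lceil h(x)/w\rceil$. Thus a stripe is an interval of $w$ indices, and a layer consists of all indices whose values lie in some interval. A \emph{$w$-box} is a nonempty intersection of a $w$-stripe and a $w$-layer, and $\bx_w(x)$ is the $w$-box containing $x$. We may regard the $w$-boxes as points of $[2n/w]\times[2n/w]$. The partitions at scale $w$ refine those at scale $2w$, and a $2w$-box is a union of at most four $w$-boxes. A $w$-box is \emph{dense} if it contains at least $w/d$ indices.

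A \emph{$w$-line} is a $w$-stripe, or a $w$-layer on which $f$ is not constant.

\begin{observation}\label{obs:line}
A $w$-line contains at most $w$ indices, and hence at most $d$ dense $w$-boxes.
\end{observation}
\begin{proof}
This is clear for a stripe. For a layer, apply~\eqref{eq:height} to indices of smallest and largest value in it.
\end{proof}

\subsection{Pieces of an appearance}

For an appearance $T$, let $G_w(T)$ be the graph on $[k]$ in which distinct $a,b$ are adjacent if $T_a$ and $T_b$ share a $w$-stripe or a $w$-layer. As $f(T_a)\ne f(T_b)$, this is the same as sharing a $w$-line. The graph only gains edges as $w$ grows, and $G_n(T)$ is complete. We say that $T$ is \emph{$w$-separated} if $G_w(T)$ has no edges.

\begin{definition}[Piece]
A \emph{$w$-piece} of $T$ is a triple $\big(w,A,(\bx_w(T_a))_{a\in A}\big)$, where $A\subseteq[k]$ is nonempty and induces a connected subgraph of $G_w(T)$.
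\end{definition}

A piece records only the boxes of the legs, so many appearances can have the same piece.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $T,T'$ be appearances, let $A$ be a connected component of $G_w(T)$, and suppose that $\bx_w(T'_a)=\bx_w(T_a)$ for all $a\in A$. Let $T''_a=T'_a$ for $a\in A$ and $T''_a=T_a$ for $a\notin A$. Then $T''$ is an appearance, and each of its pieces, at any scale, is a piece of $T$ or of $T'$.
\end{lemma}
\begin{proof}
If $a,b$ are both in $A$ or both outside $A$, then $T''_a,T''_b$ are correctly ordered in position and in value, as they come from one appearance. If $a\in A$ and $b\notin A$, then $T_a,T_b$ lie in different $w$-stripes and different $w$-layers. Their order in position and in value is therefore determined by their $w$-boxes, which are also the $w$-boxes of $T''_a,T''_b$. So $T''$ is an appearance.

At a scale $v\ge w$, the appearances $T''$ and $T$ have the same boxes, and so the same pieces. At a scale $v<w$, we have $G_v(T'')\subseteq G_w(T'')=G_w(T)$. A connected set of $G_v(T'')$ thus lies inside $A$ or outside $A$, and gives a piece of $T'$ or of $T$, respectively.
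\end{proof}

\section{Sparsification}\label{sec:sparse}

This section constructs the matching used in the analysis. The tester never computes it.

\begin{claim}\label{clm:greedy}
There are a scale $u$ and a matching $M_u$ of at least $\eps n/(kL)$ appearances, all $u$-separated, such that for every scale $w\ge u$ the legs of $M_u$ meet at most $4\kappa n/w$ of the $w$-boxes.
\end{claim}
\begin{proof}
Start with $P=[n]$ and go through the scales $w=n,n/2,\dots,1$ in this order. In phase $w$, as long as $P$ contains a $w$-separated appearance, put it into $M_w$ and remove its legs from $P$.

At the end of phase $w$, the set $P$ meets at most $2\kappa n/w$ of the $w$-boxes. Otherwise Lemma~\ref{lem:MT} gives $k$ such boxes, in distinct stripes and layers, that are arranged as $\pi$. One index of $P$ from each would form a $w$-separated appearance.

Every appearance is $1$-separated, so the final $P$ contains none. By~\eqref{eq:far}, at least $\eps n$ indices were removed, and so $|M_u|\ge\eps n/(kL)$ for some $u$. No appearance is $n$-separated, so $u<n$. For $w>u$, the legs of $M_u$ were still in $P$ after phase $w$, and so meet at most $2\kappa n/w$ of the $w$-boxes. In particular they meet at most $\kappa n/u$ of the $2u$-boxes, and hence at most $4\kappa n/u$ of the $u$-boxes.
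\end{proof}

Next we discard appearances that use light boxes or rare pieces, in the same way that one passes from a graph to a subgraph of large minimum degree.

\begin{lemma}\label{lem:matching}
There are a scale $u$ and a matching $M$ of at least $n/d$ appearances, all $u$-separated, such that for every scale $w\ge u$:
\begin{enumerate}
\item[(a)] every leg of a member of $M$ lies in a dense $w$-box;
\item[(b)] every $w$-piece of a member of $M$ is a piece of at least $\gamma w$ members of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $M_u$ from Claim~\ref{clm:greedy}. By the choice of $d$, it has at least $6\kappa Ln/d$ members. Delete every member that has a leg in a non-dense $w$-box for some $w\ge u$. Each scale accounts for at most $(4\kappa n/w)(w/d)=4\kappa n/d$ deletions, and now (a) holds.

We count the $w$-pieces of the remaining members, for $w\ge u$. List the set $A$ of a piece so that every element after the first is adjacent to an earlier one. There are $k$ choices for $|A|$, $k$ for the first element, and at most $dn/w$ for its dense box. For each later element, there are at most $k$ choices for the element, $2k$ for a line through an earlier box, and $d$ for a dense box in that line (Observation~\ref{obs:line}). The number of $w$-pieces is therefore at most
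\[
k^2\cdot\frac{dn}{w}\cdot(2k^2d)^{k-1}\ \le\ d^{2k}\,\frac nw .
\]

Now, as long as some $w$-piece with $w\ge u$ belongs to at least one but fewer than $\gamma w$ of the remaining members, delete those members. Each piece is used at most once, so each scale accounts for at most $(d^{2k}n/w)\gamma w=n/d$ deletions. The resulting matching $M$ satisfies (a) and (b), and $|M|\ge(6\kappa-4\kappa-1)Ln/d\ge n/d$.
\end{proof}

\section{Sampling a neighbor}\label{sec:neighbor}

Algorithm~\ref{alg:neighbor} looks for stripes that contain values close to $f(x)$. It is a beam search: in each round it keeps the most promising stripes and halves them.

\begin{algorithm}[ht]
\caption{$\Nb(x)$}\label{alg:neighbor}
\begin{algorithmic}[1]
\State Query $f(x)$ and let $\cS_n=\{[n]\}$.
\For{$v=n,n/2,\dots,2$}
\State From each stripe in $\cS_v$, sample and query $d^2$ independent uniform indices.
\State Sort this round's samples (with multiplicity) and $x$ by value, breaking ties arbitrarily.
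\State \emph{Keep} $x$ and all entries within $d^3$ places of it in the sorted list.
\State Let $\cS_{v/2}$ consist of both halves of every $v$-stripe that contains a kept index.
\EndFor
\State Choose a stripe uniformly from $\cS=\bigcup_v\cS_v$, and \textbf{return} a uniform index in it.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:neighbor}
$\Nb(x)$ makes at most $d^6$ queries. If $x$ and $y$ share a $w$-line and $\bx_v(y)$ is dense for every scale $v\ge w$, then it returns $y$ with probability at least $1/(2d^4w)$.
\end{lemma}
\begin{proof}
We always have $|\cS_v|\le2(2d^3+1)\le6d^3$. Hence $|\cS|\le6Ld^3\le d^4$, and the number of queries is at most $1+6(L-1)d^5\le d^6$.

Let $Y_v$ be the $v$-stripe containing $y$. It suffices to show that $Y_w\in\cS_w$ with probability at least $1/2$. If the common line is a stripe, this always holds, because $x$ is always kept. So assume that the line is a layer.

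Consider a round $v>w$, and condition on any outcome of the earlier rounds for which $Y_v\in\cS_v$. Let $R$ be the $v$-layer containing $x$ and $y$. It contains their common $w$-line, so it is a $v$-line, and $|R|\le v$. We bound the probabilities of two bad events.
\begin{itemize}
\item \emph{More than $d^3$ samples of this round fall in $R$.} The stripes of $\cS_v$ are disjoint, so the expected number is $\sum_{S\in\cS_v}d^2|S\cap R|/v\le d^2$. By Markov's inequality, the event has probability at most $1/d$.
\item \emph{No sample of this round falls in $Y_v\cap R=\bx_v(y)$.} This box is dense, so the event has probability at most $(1-1/d)^{d^2}\le e^{-d}\le1/d$.
\end{itemize}
The entries of the sorted list that lie in $R$ form a contiguous block containing $x$. If neither bad event occurs, the whole block is kept and includes an index of $Y_v$, so $Y_{v/2}\in\cS_{v/2}$. Since $Y_n\in\cS_n$, summing over the rounds gives $\Pr[Y_w\notin\cS_w]\le2L/d\le1/2$.
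\end{proof}

\section{Testing forbidden patterns}\label{sec:test}

The tester runs Algorithm~\ref{alg:trial} independently $2d^{2k^2+4k-5}$ times, and accepts if no run rejects.

\begin{algorithm}[ht]
\caption{$\mathsf{Trial}_\pi$}\label{alg:trial}
\begin{algorithmic}[1]
\State Choose $x_1\in[n]$ uniformly.
\For{$j=1,\dots,k-1$}
\State Choose $i\in[j]$ uniformly and let $x_{j+1}=\Nb(x_i)$.
\EndFor
\State Query $x_1,\dots,x_k$. \textbf{Reject} if, in some order, they are the $k$ legs of an appearance.
\end{algorithmic}
\end{algorithm}

\subsection{Proof of correctness}

Let $u$ and $M$ be as in Lemma~\ref{lem:matching}. Call an appearance \emph{good} if each of its pieces at scales $w\ge u$ is a piece of some member of $M$. Members of $M$ are good, and Lemma~\ref{lem:exchange} turns two good appearances into a good appearance. A good appearance $T$ is $u$-separated: an edge of $G_u(T)$ would give a $u$-piece with $|A|=2$, and members of $M$ have no such piece.

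Let $E_j$ be the event that some good appearance has $x_1,\dots,x_j$ as distinct legs.

\begin{claim}\label{clm:step}
For $1\le j<k$, we have $\Pr[E_{j+1}\mid E_j]\ge d^{-2k-6}$.
\end{claim}
\begin{proof}
Fix $x_1,\dots,x_j$ and a good appearance $T$ witnessing $E_j$. Write $\{x_1,\dots,x_j\}=\{T_b:b\in J\}$. Let $w$ be the largest scale at which $G_w(T)$ has no edge between $J$ and $[k]\setminus J$. Since $G_u(T)$ is edgeless and $G_n(T)$ is complete, $w$ exists and $u\le w<n$. By maximality, there are $a\notin J$ and $i\in[j]$ such that $T_a$ and $x_i$ share a $2w$-line.

Let $A$ be the component of $a$ in $G_w(T)$. It is disjoint from $J$. Since $T$ is good, Lemma~\ref{lem:matching}(b) gives at least $\gamma w$ members $T'\in M$ that have the same $w$-boxes as $T$ on $A$. Their legs $y=T'_a$ are distinct, because $M$ is a matching. Each such $y$ has two properties.
\begin{itemize}
\item If $x_{j+1}=y$, then $E_{j+1}$ holds. Indeed, Lemma~\ref{lem:exchange} gives a good appearance $T''$ with $T''_a=y$ and with $T''_b=T_b$ for all $b\in J$.
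\item $\Nb(x_i)$ returns $y$ with probability at least $1/(4d^4w)$. Indeed, $y\in\bx_w(T_a)$, so $y$ shares a $2w$-line with $x_i$. The boxes of $y$ at all scales $v\ge 2w$ are dense by Lemma~\ref{lem:matching}(a), so Lemma~\ref{lem:neighbor} applies at scale $2w$.
\end{itemize}
The trial chooses this $i$ with probability at least $1/k$. Hence $E_{j+1}$ holds with probability at least
\[
\frac1k\cdot\gamma w\cdot\frac1{4d^4w}=\frac{d^{-2k-5}}{4k}\ \ge\ d^{-2k-6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The tester rejects only when it has seen an appearance, so it accepts every $\pi$-free function. Suppose that $f$ satisfies~\eqref{eq:far}. Then $\Pr[E_1]\ge|M|/n\ge1/d$, and Claim~\ref{clm:step} gives
\[
\Pr[E_k]\ \ge\ d^{-1-(k-1)(2k+6)}=d^{-(2k^2+4k-5)}.
\]
A trial rejects whenever $E_k$ holds, so the tester accepts with probability at most $e^{-2}<1/3$.

A trial makes at most $(k-1)d^6+k\le kd^6$ queries, so the tester makes at most $2k\,d^{2k^2+4k+1}\le d^{2(k+1)^2}$. For arbitrary $n$, we run it on the padded function of Section~\ref{sec:deletion} with parameter $\eps/2$. Then $L\le\log(4n)$ and $d\le\lceil12k\kappa\log^2(4n)/\eps\rceil$, which gives the stated bound.
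\end{proof}

\end{document}
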